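\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\del}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Generic inverse mean curvature flow]{Weak inverse mean curvature flow is generically piecewise smooth in dimensions three and four}
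\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak inverse mean curvature flow of Huisken and Ilmanen is usually pictured as a smooth flow which is interrupted by isolated jumps. For an arbitrary metric this picture is false. We prove that in ambient dimensions three and four it becomes true after a conformal change of the metric which is arbitrarily small in $C^2$, and that it then persists on bounded time intervals under further $C^2$-small perturbations. On an asymptotically flat manifold the perturbed flow jumps only finitely often.
\end{abstract}

\maketitle

\section{Introduction}

We study the regularity of weak inverse mean curvature flow in a Riemannian manifold. A classical solution is a family of closed hypersurfaces with positive mean curvature $H$ and outward normal $\nu$ which satisfies
\begin{equation}\label{eq:IMCF}
(\del_tx)^\perp=H^{-1}\nu .
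\end{equation}
Classical solutions may break down. The weak solutions of \cite{HI01}, which were introduced to prove the Riemannian Penrose inequality, avoid this by jumping to outward minimising hulls. One usually thinks of them as obeying \eqref{eq:IMCF}, jumping, and then obeying \eqref{eq:IMCF} again. There are two difficulties with this description. After a jump the mean curvature vanishes on an open set, so it is not clear that a classical flow restarts. Moreover, jumps can accumulate. In this paper we show that both difficulties disappear for a generic metric.

Throughout, $(M^{n+1},g)$ is smooth, complete, connected, noncompact and without boundary, $2\le n\le6$, and $E_0\subset M$ is nonempty, open and precompact with smooth boundary. We write $|F|$ for the volume and $|\del F|$ for the perimeter of a set. The \emph{weak flow} of $E_0$ is a proper, locally Lipschitz function $u\ge0$, vanishing on $E_0$, such that for every $t>0$ the set $E_t=\{u<t\}$ minimises
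\[
J_u(F)=|\del F|-\int_F|\n u|
\]
among precompact sets $F\supset E_0$. It is unique, and we assume that it exists for $g$. This holds if $M$ is asymptotically flat \cite{HI01}, and more generally under mild isoperimetric conditions \cite{Xu23}. We put $E_t^+=\operatorname{int}\{u\le t\}$ and call $t\ge0$ a \emph{jump time} if $E_t^+\ne E_t$.

\begin{defn}
The weak flow is \emph{classical} on an interval $I$ if $(\del E_t)_{t\in I}$ is a smooth solution of \eqref{eq:IMCF}. It is \emph{piecewise smooth on $[0,T]$} if there are times $0=t_0<t_1<\dots<t_m=T$ such that it is classical on each $(t_{i-1},t_i]$.
\end{defn}

We write $g_f=e^{2f/n}g$, so that the area element of $g_f$ is $e^f$ times that of $g$. We prove the following theorem.

\begin{thm}\label{thm:main}
Suppose that $\dim M\in\{3,4\}$, and let $\ep\colon M\to(0,\infty)$ be continuous. Then there is a smooth function $f\ge0$ with $|f|+|\n f|+|\n^2f|<\ep$ such that:
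\begin{enumerate}
\item The weak flow of $E_0$ in $(M,g_f)$ exists and is piecewise smooth on $[0,T]$ for every $T$.
\item Given $T$ and a compact set $K$, the weak flow is also piecewise smooth on $[0,T]$ for every smooth metric which equals $g_f$ outside $K$ and is sufficiently close to $g_f$ in $C^2$.
\item If $g_f$ is asymptotically flat, then its weak flow has only finitely many jump times.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item A perturbation is necessary. For the metric $dr^2+a(r)^{2/n}g_{S^n}$ the weak flow of a centred ball is $u(r)=\log\inf_{s\ge r}a(s)+\mathrm{const}$. If $a$ has infinitely many small dips on a bounded interval, then jump times accumulate.
\item In (3) we mean that the complement of a compact set is diffeomorphic to the exterior of a Euclidean ball, with $|g_f-\delta|+|x||\del g_f|+|x|^2|\del^2g_f|\to0$. By choosing $\ep$ suitably we can preserve asymptotic flatness, the ADM mass and strict positivity of the scalar curvature.
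\item The restriction on the dimension enters only through Lemma~\ref{lem:continuous}. Our proof does not give density in dimensions five to seven, nor density in the $C^\infty$ topology.
\end{enumerate}
\end{rem}

Star-shaped mean convex hypersurfaces of Euclidean space flow smoothly for all time by the work of C.~Gerhardt \cite{Ger} and J.~Urbas \cite{Urb}. For the weak flow, G.~Huisken and T.~Ilmanen \cite{HI01} proved that the level sets are $C^{1,\alpha}$, and M.~Heidusch \cite{Hei} improved this to $C^{1,1}$. Further fine properties are due to L.~Benatti, A.~Pluda and M.~Pozzetta \cite{BPP} and, in the plane, to K.~Xu \cite{Xu26}.

The closest earlier work is \cite{HI08}, where G.~Huisken and T.~Ilmanen showed that a weak flow in Euclidean space is classical from the first time at which it is star-shaped, and hence for all large times. Smoothness for large times was obtained in other ambient spaces by H.~Li and Y.~Wei \cite{LW}, Y.~Shi and J.~Zhu \cite{SZ} and B.~Harvie \cite{Har}, see also \cite{Hyp}, and for the anisotropic flow by C.~Gao, Y.~Wei and R.~Zhou \cite{GWZ}. These results concern the flow after its last jump. We are not aware of an earlier result which excludes the accumulation of jumps for a dense set of metrics.

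Our method is to isolate a single obstruction to smoothness and then to remove it. The obstruction is a level set whose minimal part $\{H=0\}$ is stable but not strictly stable. We call such a level set degenerate. In its absence we estimate $(HS)^{-1}$, where $S$ is the support function with respect to a transversal vector field. This is the quantity used in \cite{HI08}, with strict stability taking the place of star-shapedness. Degenerate closed minimal hypersurfaces are removed by B.~White's bumpy metrics theorem \cite{Whi}, but we cannot apply the Sard--Smale theorem, because the weak flow is not known to depend differentiably on the metric. Instead we follow the flow and increase the metric in a thin layer just ahead of it, which leaves its past unchanged. The flow crosses this layer quickly. What remains of the perturbation beyond the layer is small compared with the volume gained, and a maximality argument in the spirit of I.~Ekeland \cite{Eke} shows that the procedure cannot get stuck.

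In section~\ref{sec:leaves} we recall the weak theory and define degeneracy. In section~\ref{sec:smoothing} we show that a flow without degenerate level sets is piecewise smooth, and in section~\ref{sec:null} we study the kernel of the second variation. We then suppose that the perturbed flows cannot be continued beyond some limit set $\wh E$, and distinguish two cases:
\begin{itemize}
\item If $\wh E$ is nondegenerate, we only have to control where a jump lands. This is done in section~\ref{sec:nondeg}.
\item If $\wh E$ is degenerate, we need the thin layer. This is the main step, and it occupies section~\ref{sec:deg}.
\end{itemize}
Theorem~\ref{thm:main} is proved in section~\ref{sec:proof}.

\section{Leaves and their area in collar coordinates}\label{sec:leaves}

\subsection*{Weak solutions}
A locally Lipschitz function $v$ is a weak solution on an open set if its sublevel sets minimise $J_v$ under compactly supported changes. We use the following facts from \cite{HI01}.
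\begin{enumerate}
\item[(W1)] If $v,v'$ are weak solutions on $U$ and $\{v'>v\}\Subset U$, then $v'\le v$. The functions $v+c$ and $\min(v,c)$ are again weak solutions, and so is the arrival time of a classical flow \cite[Section~2]{HI01}.
\item[(W2)] The weak flow exists for every smooth metric which equals $g$ outside a compact set. Its gradient is locally bounded, uniformly for metrics which are locally uniformly positive and locally bounded in $C^2$ \cite[Theorem~3.1]{HI01}.
\item[(W3)] $E_t^+$ is the largest minimiser of perimeter among precompact sets containing $E_t$. For $t>0$ we have $|\del E_t|=|\del E_t^+|=e^t|\del E_0^+|$. The hypersurfaces $\del E_s$ converge in $C^1$ to $\del E_t$ as $s\uparrow t$, and to $\del E_t^+$ as $s\downarrow t$ \cite[Section~1]{HI01}.
\item[(W4)] For almost every $t$, $H=|\n u|>0$ almost everywhere on $\del E_t$ \cite[Sections~1 and~5]{HI01}.
\end{enumerate}

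A \emph{leaf at time $t\ge0$} is any minimiser $F$ of perimeter among precompact sets containing $E_t$. Thus $E_t\subset F\subset E_t^+$. The sets $E_t^+$ for $t\ge0$ and $E_t$ for $t>0$ are leaves, and at a jump time there may be others.

A \emph{hull} is a precompact open set $F$ with $C^1$ boundary and bounded weak mean curvature which is outward minimising, that is, $|\del F|\le|\del F'|$ for all precompact $F'\supset F$. A hull has $H\ge0$, and by elliptic regularity its boundary is $W^{2,p}$ for all $p<\infty$. We say that sets converge in $C^1$ if they converge in $L^1$ and their boundaries converge as $C^1$ graphs.

\begin{lemma}[Compactness of leaves]\label{lem:compact}
Every leaf is a hull. Leaves which lie in a fixed compact set, and which belong to a family of metrics with the uniform bounds of \textup{(W2)}, satisfy $0\le H\le\Lambda$ with a fixed $\Lambda$ and are precompact in $C^1$.
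\end{lemma}

\begin{proof}
A leaf $F$ at time $t$ has $J_u(F)=J_u(E_t^+)$, so it minimises $J_u$ among sets containing $E_0$. For any precompact $F'$ the divergence theorem gives
\[
|\del(F'\cup E_0)|-|\del F'|\le|\del E_0|-|\del(F'\cap E_0)|\le C|E_0\setminus F'|.
\]
Hence $|\del F|\le|\del F'|+\Lambda|F\setminus F'|$. As $n\le6$, the claims follow from the regularity theory for almost minimisers of perimeter, see \cite[Theorem~1.3]{HI01}.
\end{proof}

Outward minimality passes to the limit when $F_j\to F$ in $L^1$ within a compact set and the metrics converge uniformly. Indeed, for $F'\supset F$ submodularity of the perimeter gives $|\del(F'\cap F_j)|\le|\del F'|$ in the $j$th metric, and we may use lower semicontinuity.

\begin{lemma}[Dependence on the metric]\label{lem:dependence}
Let $g_j\to g$ in $C^2$, with $g_j=g$ outside a compact set $K$. Then the weak flows satisfy $u_j\ge u-C$, and $u_j\to u$ locally uniformly. Leaves of $g_j$ at times $t_j\to t$ subconverge in $C^1$ to a leaf of $g$ at time $t$.
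\end{lemma}

\begin{proof}
We may assume $\ov E_0\subset K$. Comparing $u_j$ with $\min(u,s)-\max_Ku-1$ on $M\setminus K$ and letting $s\to\infty$ gives the lower bound. By (W2) the $u_j$ subconverge. The limit is a weak solution by \cite[Theorem~2.1]{HI01}, which allows converging metrics as in \cite[Lemma~7.1]{HI01}. It is proper, so it equals $u$. A limit $F$ of leaves is outward minimising and satisfies $E_t\subset F\subset E_t^+$. Hence $|\del F|\le|\del E_t^+|$, and $F$ is a leaf.
\end{proof}

\begin{lemma}[Increasing the metric ahead of the flow]\label{lem:past}
Let $t>0$, and let $q\in C_c^\infty(M)$ be nonnegative and zero on $E_t$. Then the weak flow $u'$ of $g_q$ satisfies $\min(u',t)=\min(u,t)$. Its leaves at time $t$ are those leaves of $g$ at time $t$ on whose boundary $q$ vanishes.
\end{lemma}

\begin{proof}
The change of metric does not decrease any perimeter. It does not affect the perimeters of the sublevel sets of $\min(u,t)$, nor the gradient term in $J_{\min(u,t)}$. So $\min(u,t)$ is a weak solution for $g_q$ on $M\setminus\ov E_0$. For $\eta>0$, (W1) gives $\min(u,t)-\eta\le u'$ and $\min(u',t)-\eta\le\min(u,t)$, which proves the first claim. The second follows from the definition of a leaf.
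\end{proof}

\subsection*{The area functional in a collar}
Let $E$ be a hull. The flow of a smooth vector field transversal to $\del E$ gives a collar $\Sigma\times(-1,1)$ with coordinates $(x,z)$, where $\Sigma$ is a smooth closed hypersurface and $E=\{z<y(x)\}$ within the collar. We fix a metric on $\Sigma$, with gradient $D$ and measure $dx$. The area of a graph is
\[
\cA(y)=\int_\Sigma\Phi(x,y,Dy)\,dx,
\]
where $\Phi=\Phi(x,z,\xi)>0$ and $\Phi_{\xi\xi}>0$. With the support function $S=\langle\del_z,\nu\rangle>0$ and $h=h(y)=HS\Phi$, its derivatives are
\begin{align}
\cA'(y)[\psi]&=\int\Phi_\xi\cdot D\psi+\Phi_z\psi=\int h\psi,\label{eq:first}\\
\cA''(y)(\psi,\zeta)&=\int\Phi_{\xi\xi}(D\psi,D\zeta)+\Phi_{\xi z}\cdot D(\psi\zeta)+\Phi_{zz}\psi\zeta=:\int\zeta\,\cL\psi.\label{eq:second}
\end{align}
We write $\cA''(y)[\psi]=\cA''(y)(\psi,\psi)$. The coefficients in \eqref{eq:first} and \eqref{eq:second} depend continuously on $y\in C^1$ and $g\in C^2$. On bounded sets of graphs and of uniformly positive metrics we have G\aa rding's inequality
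\begin{equation}\label{eq:garding}
\cA''(y)[\psi]\ge c\|\psi\|_{H^1}^2-C\|\psi\|_{L^2}^2.
\end{equation}

\subsection*{Degeneracy}
For a closed hypersurface $N$ which is $W^{2,p}$ for all $p<\infty$ we put
\[
Q(\varphi)=\int_N|\n\varphi|^2-\big(|A|^2+\Ric(\nu,\nu)\big)\varphi^2,\qquad
\cZ=\{\varphi\in H^1(N):H\varphi=0\text{ a.e.}\}.
\]

\begin{defn}
$N$, or the set which it bounds, is \emph{nondegenerate} if $Q(\varphi)>0$ for all $\varphi\in\cZ\setminus\{0\}$. Otherwise it is \emph{degenerate}.
\end{defn}

In particular, $N$ is nondegenerate if $H>0$.

\begin{lemma}\label{lem:forms}
If $\psi\in H^1(\Sigma)$ and $h\psi=0$ almost everywhere, then $\cA''(y)[\psi]=Q(S\psi)$.
\end{lemma}

\begin{proof}
Suppose first that $y$ and $\psi$ are smooth and arbitrary, and put $\varphi=S\psi$. Under the variation $\psi\del_z$ the mean curvature changes by $-\Delta\varphi-(|A|^2+\Ric(\nu,\nu))\varphi+\psi\langle\del_z^\top,\n H\rangle$. Also $S\Phi=\mu(x,y)$, where $\mu(x,z)$ is the volume density of the collar. Integrating by parts,
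\[
\cA''(y)[\psi]=Q(S\psi)+\int_NH\Big(S\psi^2\frac{\mu_z}{\mu}-\dv_N(S\psi^2\del_z^\top)\Big).
\]
By approximation this holds for $y\in W^{2,p}$ with $p$ large and $\psi\in H^1$. The last integrand contains the factor $H\psi$.
\end{proof}

Multiplication by $S\in W^{1,p}$ is an isomorphism of $H^1$. We may therefore test degeneracy with $\cA''$ in any collar, and we also write $\cZ$ for the space $\{\psi\in H^1(\Sigma):h\psi=0\}$.

\begin{lemma}[Coercivity]\label{lem:coercive}
Let $y_0$ be a nondegenerate graph with $H\ge0$. Then there are $\kappa,c,\delta_0>0$ such that
\begin{equation}\label{eq:coercive}
\cA''(y)[\psi]+\kappa\int h\psi^2\ge c\|\psi\|_{H^1}^2\qquad\text{for all }\psi\in H^1(\Sigma),
\end{equation}
whenever $y$ is $\delta_0$-close to $y_0$ in $C^1$ and the metric is $\delta_0$-close to $g$ in $C^2$ on the collar. In particular, all such graphs are nondegenerate.
\end{lemma}

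\begin{proof}
Suppose that \eqref{eq:coercive} fails at $y_0$ for $\kappa=j$ and $c=1/j$, with functions $\psi_j$ of unit $H^1$ norm. By \eqref{eq:garding} a weak limit $\psi$ is nonzero. It lies in $\cZ$ and has $\cA''(y_0)[\psi]\le0$, a contradiction. The left hand side of \eqref{eq:coercive} equals $\cA''(y)[\psi]+\kappa\cA'(y)[\psi^2]$, and this form on $H^1$ depends continuously on $y\in C^1$ and $g\in C^2$.
\end{proof}

\section{Smoothing estimates}\label{sec:smoothing}

We fix $y_0$, $\kappa$ and $\delta_0$ as in Lemma~\ref{lem:coercive}, and consider smooth metrics which are $\delta_0$-close to $g$ in $C^2$. For graphs, \eqref{eq:IMCF} becomes
\begin{equation}\label{eq:graph}
\del_ty=\psi:=\frac1{HS}=\frac\Phi h .
\end{equation}
Unless stated otherwise, the constants in this section depend only on $y_0$, $g$ and $\Lambda$.

\begin{lemma}[Speed estimate]\label{lem:speed}
Let $y$ be a smooth solution of \eqref{eq:graph} on $[0,t_1]$, $t_1\le1$, with $0<H\le\Lambda$ initially and $\|y(t)-y_0\|_{C^1}\le\delta_0$ throughout. Then $c\le\psi\le Ct^{-1/2}$.
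\end{lemma}

\begin{proof}
In the normal parametrisation,
\[
(\del_t-H^{-2}\Delta)H=-2H^{-3}|\n H|^2-H^{-1}\big(|A|^2+\Ric(\nu,\nu)\big).
\]
Hence $H^2\le\Lambda^2+Ct$, which gives the lower bound.

For $p>0$ put $I_p=\int\Phi\psi^p=\int\Phi^{p+1}h^{-p}$. We have $\del_th=\cL\psi$ and $\del_t\Phi=\Phi_z\psi+\Phi_\xi\cdot D\psi$. Using \eqref{eq:first} with the test function $\psi^{p+1}$, we find
\begin{equation}\label{eq:Ip}
I_p'=I_p+p\int\Phi_z\psi^{p+1}-p\,\cA''(y)(\psi,\psi^{p+1}).
\end{equation}
With $v=\psi^{(p+2)/2}$,
\begin{equation}\label{eq:power}
\cA''(y)(\psi,\psi^{p+1})=\cA''(y)[v]-\frac{p^2}{(p+2)^2}\int\Phi_{\xi\xi}(Dv,Dv).
\end{equation}

First fix $p=p_*\in(0,1)$ so small that the last term is absorbed by \eqref{eq:coercive}. Since $\int hv^2=I_{p+1}$, the inequalities of Young and H\"older give
\[
I_p'\le-cI_{p+2}+C(I_p+I_{p+1})\le-cI_p^{1+2/p}+C.
\]
Therefore $I_{p_*}\le Ct^{-p_*/2}$.

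For $p\ge3$ we have $4p(p+1)\ge(p+2)^2$, so \eqref{eq:Ip} and \eqref{eq:power} yield
\[
I_p'\le-c\int|Dv|^2+Cp^2\Big(1+\int v^2\Big),
\]
with constants independent of $p$. Put $m_p=\max\{1,\sup_tt^{1/2}I_p^{1/p}\}$. For $p=3$ we use $\int v^2\le\eta\int|Dv|^2+C_\eta(\int v^\theta)^{2/\theta}$ with $\theta=2p_*/5$. This gives $I_3'\le-cI_3^{5/3}+Ct^{-5/2}$, so $m_3\le C$. For general $p$ we use Nash's inequality $\int v^2\le\eta\int|Dv|^2+C\eta^{-n/2}(\int v)^2$ with $\eta=cp^{-2}$, and obtain
\[
I_p'\le-cp\,I_p^{1+2/p}+Cp^{n+2}\big(m_{(p+2)/2}\,t^{-1/2}\big)^{p+2}.
\]
Comparison with functions of the form $(mt^{-1/2})^p$ gives
\[
m_p\le\max\big\{C,\ (Cp^{n+2})^{1/(p+2)}m_{(p+2)/2}\big\}.
\]
Iterating along $p=2+2^j$, as in Moser's method, we see that these $m_p$ are bounded.
\end{proof}

\begin{prop}[Existence of a classical flow]\label{prop:start}
There are $\delta,\tau,c>0$ with the following property. Suppose that the metric is smooth and $\delta$-close to $g$ in $C^2$, and that $y$ is a graph with $0\le H\le\Lambda$ and $\|y-y_0\|_{C^1}\le\delta$. Then \eqref{eq:graph} has a smooth solution on $(0,\tau]$ with $\del_ty\ge c$ which converges uniformly to $y$ as $t\to0$.
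\end{prop}

\begin{proof}
We first approximate $y$. Fix $p>n$. Choose smooth functions $y_j\to y$ in $C^0$ and $h_j\to h(y)$ in $L^p$, with $0<h_j\le\sup h(y)+1$, and consider the equation
\[
h(\wt y)=h_je^{-\kappa(\wt y-y_j)}.
\]
The limiting equation is solved by $y$, with linearisation $\cL+\kappa h\colon W^{2,p}\to L^p$. This operator is Fredholm of index zero, and it is injective by \eqref{eq:coercive}. The implicit function theorem gives solutions $\wt y_j\to y$ in $W^{2,p}$. They are smooth and satisfy $0<H\le C$.

Now solve \eqref{eq:graph} from $\wt y_j$. While the solution stays $\delta_0$-close to $y_0$, Lemma~\ref{lem:speed} gives $H\le C$ and $|y(t)-\wt y_j|\le C\sqrt t$. The first bound controls $y(t)$ in every $W^{2,p}$. By interpolation, $\|y(t)-y_0\|_{C^1}\le\delta_0/2$ for $t\le2\tau$, provided $\delta$ and $\tau$ are small.

Away from $t=0$ the function $h$ is bounded above and below by positive constants. The equation $\del_th=\cL(\Phi/h)$ has the form
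\[
\del_th=\dv\big(h^{-2}\Phi\,\Phi_{\xi\xi}Dh\big)+b\cdot Dh+\dv G_1+G_0,
\]
where $b$ is bounded and $G_0,G_1$ are bounded in every $L^p$. So $h$ has a H\"older bound by \cite[Chapter~III, Theorem~10.1]{LSU}. Elliptic and then parabolic Schauder estimates bound all derivatives of $y$ for positive times, with constants which may depend on the metric but not on $j$. Hence the solutions exist on $[0,\tau]$, and a subsequence converges to the required flow.
\end{proof}

\begin{lemma}\label{lem:identify}
Let $G_r$, $0<r\le\tau$, be the sets bounded by a flow as in Proposition~\ref{prop:start} which starts from $\del E_t^+$. If $0<s<\tau$ and $\ov E_{t+s}\subset G_\tau$, then $E_{t+r}=G_r$ for $0<r\le s$.
\end{lemma}

\begin{proof}
Let $\wt u$ be the arrival time of the classical flow on $U=G_\tau\setminus\ov{E_t^+}$. Both $\wt u$ and $u-t$ vanish on $\del E_t^+$ and are at least $s$ on $\del G_\tau$. For $\eta>0$, (W1) gives $\min(\wt u,s)-\eta\le u-t$ and $\min(u-t,s)-\eta\le\wt u$ on $U$. Hence $\min(\wt u,s)=\min(u-t,s)$.
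\end{proof}

\begin{cor}\label{cor:criterion}
\begin{enumerate}[(i)]
\item If $E_t^+$ is nondegenerate, then the flow is classical on some interval $(t,t+s]$.
\item If $t>0$ and $E_t$ is nondegenerate, then the flow is classical on some interval $(t-s,t]$. If also $E_t=E_t^+$, it is classical in a neighbourhood of $t$.
\item If all leaves at times in $[0,T]$ are nondegenerate, then the flow is piecewise smooth on $[0,T]$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), start the flow of Proposition~\ref{prop:start} from $E_t^+$. By (W3), Lemma~\ref{lem:identify} applies for small $s$.

For (ii), let $y_0$ describe $\del E_t$. As $s\to0$ we have $E^+_{t-s}\to E_t$ in $C^1$. The classical flow from $E^+_{t-s}$ exists for a time $\tau$ and has speed at least $c$, where $\tau$ and $c$ do not depend on $s$. For small $s$, the set $G_\tau$ therefore contains a fixed neighbourhood of $\ov E_t$, and Lemma~\ref{lem:identify} applies. If $E_t=E_t^+$, this neighbourhood also contains $\ov E_{t+s}$.

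Part (iii) follows from (i), (ii) and the compactness of $[0,T]$.
\end{proof}

\section{Null functions}\label{sec:null}

In the next two lemmas $E$ is a hull and $N=\del E$, and the metric only needs to be $C^3$.

\begin{lemma}[Quantitative stability]\label{lem:stability}
For every $L$ there are $C,s_0>0$ such that
\[
Q(\varphi)\ge-\frac Cs\int_NH\varphi-Cs^{5/6}
\]
whenever $0<s<s_0$, $0\le\varphi\le L$ and $\|\varphi\|_{H^1}\le L$.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is Lipschitz. Let $X$ be a smooth vector field which is uniformly close to $\nu$ on $N$. For small $s$ the homotopy $\exp_x(\lambda s\varphi X)$, $0\le\lambda\le1$, stays outside $E$. Add to $E$ the points which it covers an odd number of times. The boundary modulo two of the resulting set is the image of $N$ at $\lambda=1$. Since $E$ is outward minimising, the area of this image, counted with multiplicity, is at least $|\del E|$. Letting $X\to\nu$ in $W^{1,p}(N)$, we obtain
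\begin{equation}\label{eq:jac}
\int_N(J-1)\ge0,
\end{equation}
where $J$ is the Jacobian of $x\mapsto\exp_x(s\varphi\nu)$.

After parallel transport, the differential of this map is $e\mapsto Pe+s(\n_e\varphi)\nu$ with $Pe\perp\nu$. The Jacobi equation gives
\[
P=I+s\varphi A-\tfrac12s^2\varphi^2R(\cdot,\nu)\nu+O\big(s^3(1+|A|)\big),
\]
and $J^2=(\det P)^2+s^2|\operatorname{cof}(P)\n\varphi|^2$. On the set $\{|A|\le s^{-1/18}\}$ it follows that
\[
J\le1+sH\varphi+\frac{s^2}2\Big(|\n\varphi|^2+\big(H^2-|A|^2-\Ric(\nu,\nu)\big)\varphi^2\Big)+Cs^{17/6}(1+|\n\varphi|^2).
\]
On the complement the same inequality holds with an additional error $C(1+|A|)^n(1+|\n\varphi|)$. As $A$ lies in every $L^p$, the complement has measure $O(s^m)$ for every $m$, and this error integrates to $O(s^3)$. We insert these estimates into \eqref{eq:jac} and use $H^2\varphi^2\le CH\varphi$.
\end{proof}

Letting $s\to0$ and using truncation, we see that $Q\ge0$ on $\cZ$. Hence the \emph{null functions} form a linear space
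\[
\cN=\{\varphi\in\cZ:Q(\varphi)=0\},
\]
which is $Q$-orthogonal to $\cZ$. It is closed under $\varphi\mapsto|\varphi|$, and it has finite dimension by \eqref{eq:garding}. The hull is degenerate precisely if $\cN\ne\{0\}$.

\begin{lemma}[Continuity of null functions]\label{lem:continuous}
If $n\le3$, then every $\varphi\in\cN$ is continuous. In particular, $\{\varphi\ne0\}$ is an open subset of $N$ on which $N$ is minimal.
\end{lemma}

\begin{proof}
We may assume $\varphi=S\psi\ge0$. For smooth $\zeta\ge0$ and $s>0$ we have $(\psi-s\zeta)_+\in\cZ$ and $(\psi-s\zeta)_-\le s\zeta$. By \eqref{eq:garding},
\[
0\le\cA''[\psi-s\zeta]-\cA''[(\psi-s\zeta)_-]\le-2s\cA''(\psi,\zeta)+Cs^2.
\]
So $\cL\psi\le0$ weakly, and $\varphi$ is bounded by \cite[Theorem~8.17]{GT}.

Let $B_r$ be a small coordinate ball in $N$, and let $\wt\varphi$ be obtained from $\varphi$ by harmonic replacement in $B_r$. Then $0\le\wt\varphi\le\sup\varphi$, $\|\wt\varphi\|_{H^1}\le C$ and $\int H\wt\varphi\le Cr^n$. Writing $d=\int|\n(\varphi-\wt\varphi)|^2$, we also have
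\[
Q(\wt\varphi)\le-d+C\int_{B_r}(1+|A|^2)\le-d+Cr^{n-1/2}.
\]
Lemma~\ref{lem:stability} with $s=r^{n/2}$ gives
\[
d\le C\big(r^{n/2}+r^{5n/12}+r^{n-1/2}\big)\le Cr^{n-7/4},
\]
where the last step uses $n\le3$. The metric of $N$ is H\"older continuous, so harmonic functions have interior gradient estimates. Thus, for $r'<r$,
\[
\int_{B_{r'}}|\n\varphi|^2\le C\Big(\frac{r'}r\Big)^n\int_{B_r}|\n\varphi|^2+Cr^{n-7/4}.
\]
Campanato's iteration gives $\int_{B_r}|\n\varphi|^2\le Cr^{n-2+1/4}$, and Morrey's lemma shows that $\varphi$ is H\"older continuous.
\end{proof}

From now on $n\in\{2,3\}$. The next lemma treats a single jump. It uses the familiar device of a conformal factor which is quadratic in the distance from a minimal hypersurface, as in \cite{IMN}.

\begin{lemma}[Landing of a jump]\label{lem:landing}
Suppose that $t=0$, or that $t>0$ and $\del E_t$ is smooth with $H>0$. Then there is a smooth $q\ge0$, supported in any given neighbourhood of $\ov{E_t^+}$, such that for every $\eta>0$ the leaves of $g_{\eta q}$ at time $t$ are nondegenerate and include $E_t^+$. If $t>0$, then $q$ vanishes on $E_t$.
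\end{lemma}

\begin{proof}
Let $\cN$ be the null space of $E_t^+$, and suppose first that $t>0$. Almost everywhere on $\del E_t^+\cap\del E_t$ the two mean curvatures agree, so null functions vanish there. The rest of $\del E_t^+$ is smooth and minimal. Let $d$ be the signed distance from this part. As $\dim\cN<\infty$, there is a cutoff function $\chi\ge0$, supported near a compact subset of this part and away from $\ov E_t$, with $\int\chi\varphi^2>0$ for all $\varphi\in\cN\setminus\{0\}$. Put $q=q_1+\chi d^2$, where $q_1\ge0$ is smooth, is positive exactly on $E_t^+\setminus\ov E_t$, and vanishes to infinite order elsewhere.

In the metric $g_{\eta q}$ the mean curvature of $\del E_t^+$ is unchanged, and $Q(\varphi)$ increases by $2\eta\int\chi\varphi^2$. So $E_t^+$ becomes nondegenerate. By Lemma~\ref{lem:past}, any leaf $F$ at time $t$ has $\del F\subset\del E_t\cup\del E_t^+$. Let $\varphi\ge0$ be a null function of $F$. The open set $\{\varphi>0\}$ is minimal, so it meets $\del E_t$ in a set of measure zero. It is therefore an open subset of $\del E_t^+$. Since $\varphi$ is continuous, its extension by zero from this set is a null function of $E_t^+$. Hence $\varphi=0$.

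If $t=0$, we let $q_1$ be positive exactly on $E_0^+$. For $\chi d^2$ we use the open subset of $\del E_0^+$ on which some null function is nonzero, which is smooth by Lemma~\ref{lem:continuous}. Again $E_0^+$ becomes nondegenerate and keeps its perimeter. Any leaf $F$ of $g_{\eta q}$ at time $0$ is a leaf of $g$ with $q=0$ on $\del F$. So $\del F\subset\del E_0^+$, and the equality of the perimeters gives $F=E_0^+$.
\end{proof}

\section{Continuation in case the limit is nondegenerate}\label{sec:nondeg}

We call $E_t$ a \emph{good leaf} if $t>0$, $E_t=E_t^+$, and all leaves at times in $[0,t]$ are nondegenerate. By Corollary~\ref{cor:criterion} a good leaf is smooth with $H>0$. This section and the next prove the following.

\begin{prop}\label{prop:finite}
Let $E^0$ be a good leaf of $g$ at a time less than $T$, and put $K=\{u\le T+3\}$. For every $\ep>0$ there is a smooth $f\ge0$, supported in $K$ and zero on $E^0$, such that $\|f\|_{C^2}\le\ep$ and $g_f$ has a good leaf at a time greater than $T$.
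\end{prop}

Here $\|f\|_{C^j}=\sup\sum_{i\le j}|\n^if|$, and norms and volumes are taken with respect to $g$. By Lemma~\ref{lem:dependence} we may decrease $\ep$ so that, for all $f$ supported in $K$ with $\|f\|_{C^2}\le\ep$, the leaves of $g_f$ up to time $T+1$ lie in $\{u\le T+2\}$. Put $\beta=\ep/(2|K|)$.

\begin{defn}
A triple $(f,w,E)$ is \emph{admissible} if $f$ and $w$ are smooth and supported in $K$, and
\begin{enumerate}[(i)]
\item $f\ge0$, $f=0$ on $E^0$ and $\|f\|_{C^2}\le\ep$,
\item $E\supset E^0$ is a good leaf of $g_f$,
\item $f=w$ on $M\setminus E$, and $\|w\|_{C^4}\le\beta|E|$.
\end{enumerate}
\end{defn}

Thus the part of the perturbation which still lies ahead of the flow is controlled in $C^4$ by the enclosed volume. The triple $(0,0,E^0)$ is admissible.

We assume for a contradiction that the leaf of every admissible triple has time at most $T$. Then the supremum $V$ of $|E|$ over all admissible triples is at most $|K|$. Choose admissible triples $(f_k,w_k,F_k)$ with $|F_k|\to V$, and let $t_k$ be the time of $F_k$. After passing to a subsequence,
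\[
w_k\to\wh w\text{ in }C^3,\qquad F_k\to\wh E\text{ in }C^1,
\]
where $\wh w\in C^{3,1}$. Since $f_k=w_k$ on $M\setminus F_k$, the sets $F_k$ are hulls for $g_{w_k}$, with uniformly bounded mean curvature. Hence $\wh E$ is a hull for $\wh g=g_{\wh w}$. We also note that
\begin{equation}\label{eq:room}
\|f_k+q\|_{C^2}\le\ep\qquad\text{if $q=0$ on $F_k$ and }\|q\|_{C^2}\le\ep/2.
\end{equation}

\begin{lemma}\label{lem:limitdeg}
$\wh E$ is degenerate.
\end{lemma}

\begin{proof}
Suppose not. Then there are $k$ and $\eta>0$ such that every leaf $F\supset F_k$ of $g_{f_k}$ with time at most $T+1$ and $|F|\le V+\eta$ is nondegenerate. Indeed, as $k\to\infty$ and $\eta\to0$ such leaves converge to $\wh E$ in $L^1$, hence in $C^1$, and Lemma~\ref{lem:coercive} applies to the metrics $g_{w_k}$.

For the flow of $g_{f_k}$ put $t=\sup\{s\le T+1:|E_s|\le V+\eta\}$, so that $t>t_k$. The leaf $E_t$ and all leaves at earlier times are nondegenerate. If $t>T$, there is a good leaf $E$ at a time in $(T,t)$, and $(f_k,w_k,E)$ contradicts our assumption. So $t\le T$ and $|E_t^+|\ge V+\eta$.

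By Corollary~\ref{cor:criterion}, $\del E_t$ is smooth with $H>0$. Let $q$ be a small positive multiple of the function in Lemma~\ref{lem:landing}. By Lemma~\ref{lem:past} and Corollary~\ref{cor:criterion}, the metric $g_{f_k+q}$ has a good leaf $E\supset E_t^+$. If $\|q\|_{C^4}\le\min(\beta\eta,\ep/2)$, then $(f_k+q,w_k+q,E)$ is admissible. As $|E|>V$, this is a contradiction.
\end{proof}

\section{Continuation in case the limit is degenerate}\label{sec:deg}

We now construct an admissible triple of volume greater than $V$ when $\wh E$ is degenerate. Fix a collar for $\wh E$ inside $K$, and let $\wh y$ and $y_k$ be the graph functions of $\wh E$ and $F_k$. The functional $\cA$ and its integrand $\Phi$ refer to $\wh g$. We write
\[
\wh h=h(\wh y),\qquad\wh\Phi=\Phi(x,\wh y,D\wh y),\qquad\cB=\cA''(\wh y),
\]
and regard the spaces $\cN\subset\cZ$ of $\wh E$ as subspaces of $H^1(\Sigma)$.

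By Lemma~\ref{lem:continuous} the set $\Omega=\bigcup_{\psi\in\cN}\{\psi\ne0\}$ is open. We have $\wh h=0$ on $\Omega$, so $\wh y\in C^4(\Omega)$ by Schauder theory. Summing the absolute values of a basis, we obtain $\psi_0\in\cN$ with $\psi_0\ge0$ on $\Sigma$ and $\psi_0>0$ on $\Omega$. We fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and
\begin{equation}\label{eq:chi}
\int\chi\psi^2>0\qquad\text{for all }\psi\in\cN\setminus\{0\}.
\end{equation}

\subsection*{The perturbation}
The construction depends on a small length $\ell>0$, the thickness of the layer.

To prevent large jumps we use a function $\omega=\sum_j\omega^j$ which is positive exactly on $\{u<T+3\}\setminus\ov{\wh E}$. Here the $\omega^j\ge0$ are smooth with compact support in this open set, and $\sum\|\omega^j\|_{C^4}\le1$. Put $\omega_\ell=\sum_{j\le1/\ell}\omega^j$. We choose $k=k(\ell)$ so large that $\omega_\ell=0$ on $F_k$ and
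\[
\|y_k-\wh y\|_{C^1}+\|w_k-\wh w\|_{C^3}+\big(V-|F_k|\big)\le\ell^3.
\]
By mollification we also choose a smooth $\wt y$ with $\|\wt y-\wh y\|_{C^1}\le\ell^3$, whose $C^4$ norm near $\supp\chi$ is bounded independently of $\ell$.

We have no bound for $y_k$ in $C^2$, so we measure the height above it by a regularised distance, compare \cite{Lie}. Let $e=y_k-\wt y$ and $e^r=\exp(r^2\Delta_\Sigma)e$. The function $(x,r)\mapsto e^r(x)$ is smooth, and the standard heat kernel estimates give
\[
|e^r|+|D_{x,r}e^r|+|r|\,|D^2_{x,r}e^r|\le C\|e\|_{C^1}\le C\ell^3\qquad\text{for }|r|\le1.
\]
Fix $\theta\in C_c^\infty(-1,1)$ with $\theta(0)=1$, and define $\rho=\rho(x,z)$ by
\[
z=\wt y(x)+\rho+\theta(\rho/\ell)\,e^\rho(x).
\]
The derivative of the right hand side in $\rho$ is $1+O(\ell^2)$, so $\rho$ is well defined and smooth. In the collar $F_k=\{\rho<0\}$, and $\rho=z-\wt y$ where $z-\wt y\ge\ell$. Over $\supp\chi$ and for $\rho\ge0$,
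\begin{equation}\label{eq:rho}
|\rho-(z-\wh y)|\le C\ell^3,\qquad|D\rho-D(z-\wt y)|\le C\ell^2,\qquad\min(\rho,\ell)\,|D^2\rho|\le C\ell,
\end{equation}
where $D$ includes the derivative in $z$ for functions on the collar.

For $0<\sigma<\ell/2$, let $\gamma\colon\bbR\to[0,\infty)$ be smooth with
\[
\gamma=0\text{ on }(-\infty,0],\qquad0\le\gamma''\le1,\qquad\gamma''=1\text{ on }[\sigma,\ell],\qquad\gamma''=0\text{ on }[2\ell,\infty).
\]
Then $0\le\gamma'(r)\le\min(r,2\ell)$ for $r\ge0$, and
\begin{equation}\label{eq:gamma}
\gamma(r)\ge\tfrac\ell2(r-\ell)\text{ for all }r,\qquad\gamma''(r)+\ell^{-1}\gamma'(r)\ge\tfrac12\text{ for }r\ge\sigma.
\end{equation}
For $r\ge2\ell$ we have $\gamma(r)=a_1r+a_0$, where $|a_0|+|a_1|\le C\ell$. Let $\vartheta\in C_c^\infty(-1,1)$ be nonnegative and equal to one near the range of $\wh y$. For $0<b\le1$ we define
\begin{align*}
q&=b\,\chi(x)\vartheta(z)\gamma(\rho)+\ell\omega_\ell,\qquad f'=f_k+q,\\
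w'&=w_k+b\,\chi(x)\vartheta(z)\big(a_1(z-\wt y)+a_0\big)+\ell\omega_\ell.
\end{align*}
The function $q$ is nonnegative and vanishes on $F_k$. By \eqref{eq:rho},
\begin{equation}\label{eq:q}
|q|+|Dq|\le C\ell,\qquad D^2q=b\chi\vartheta\,\gamma''(\rho)\,D\rho\otimes D\rho+O(\ell),
\end{equation}
uniformly in $b$ and $\sigma$. We fix $b$, independently of $\ell$, so that $\|q\|_{C^2}\le\ep/2$ for small $\ell$. Then $\|f'\|_{C^2}\le\ep$ by \eqref{eq:room}, and $F_k$ is a good leaf of $g_{f'}$ by Lemma~\ref{lem:past}. Furthermore,
\begin{equation}\label{eq:tail}
\|w'-w_k\|_{C^4}\le C_1\ell,\qquad f'=w'\text{ outside }F_k\cup\{x\in\supp\chi,\ z<\wt y+2\ell\}.
\end{equation}
For the rest of this section, leaves are leaves of $g_{f'}$. It remains to choose $\sigma$.

\begin{lemma}\label{lem:sigma}
For fixed $\ell$ and sufficiently small $\sigma$, every leaf $F\supset F_k$ whose boundary meets $\{\rho<\sigma\}$ is nondegenerate.
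\end{lemma}

\begin{proof}
By (W2) such a leaf has time at most $t_k+C\sigma$. As $\sigma\to0$, any limit of such leaves contains $F_k$ and has $g_{f_k}$-perimeter at most that of $F_k$. So it equals $F_k$, which is the only leaf of $g_{f_k}$ at time $t_k$.

Suppose that a sequence of these leaves is degenerate, and take corresponding null functions of unit $L^2$ norm. The metrics are bounded in $C^2$, so by \eqref{eq:garding} these functions have a weak limit $\psi\ne0$ in $H^1$. Both $q$ and $Dq$ tend to zero along the leaves. Applying \eqref{eq:first} to the squares of the null functions, we obtain $\int h_k\psi^2=0$, where $h_k$ is the first variation of $F_k$ in $g_{f_k}$. But $h_k>0$.
\end{proof}

We fix such a $\sigma=\sigma(\ell)$.

\subsection*{The perturbed leaves}
Fix $L\ge1$, and consider the leaves $F$ at times $t_k+t$ with $0\le t\le L\ell^2$. The symbols $o(\cdot)$ refer to $\ell\to0$ with $L$ fixed, and are uniform in $F$.

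\begin{lemma}[Height estimate]\label{lem:height}
For small $\ell$, $\del F$ is the graph of $\wh y+v$, where
\[
v\ge-\ell^3,\qquad\|v\|_{C^1}=o(1),\qquad\|v\|_{H^1}\le C(L)\ell.
\]
Moreover, $\cB(v,\psi)=o(\ell)$ for every $\psi\in\cN$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $L$. By (W3), the $g_{f'}$-perimeter of $F$ is $e^t$ times that of $F_k$. Since $F_k$ is outward minimising for $g_{f_k}$, it follows that
\begin{equation}\label{eq:budget}
\int_{\del F}q\le C\ell^2.
\end{equation}
In particular $\int_{\del F}\omega_\ell\to0$. Any $C^1$ limit of the sets $F$ therefore contains $\wh E$ and has its boundary in $\del\wh E$. It has the same $\wh g$-perimeter as $\wh E$, so it equals $\wh E$. This proves that $\del F$ is a graph with $\|v\|_{C^1}=o(1)$. The lower bound for $v$ holds because $F\supset F_k$.

As $q\ge0$, we also have $\cA(\wh y+v)\le\cA(\wh y)+C\ell^2$. Taylor's formula gives
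\begin{equation}\label{eq:taylor}
\int\wh hv+\tfrac12\cB[v]\le C\ell^2+o(1)\|v\|_{H^1}^2,
\end{equation}
where $\int\wh hv\ge-C\ell^3$. From \eqref{eq:rho}, \eqref{eq:gamma} and \eqref{eq:budget} we get $\int\chi v\le C\ell$.

Suppose that $m=\|v\|_{H^1}$ satisfies $m/\ell\to\infty$ along a sequence, and let $\psi\ge0$ be a weak limit of $v/m$. Dividing \eqref{eq:taylor} by $m$ shows that $\psi\in\cZ$. Dividing by $m^2$ and using \eqref{eq:garding} shows that $\psi\ne0$ and $\cB[\psi]\le0$. So $\psi\in\cN\setminus\{0\}$. However, $\int\chi\psi=0$, which contradicts \eqref{eq:chi}.

Hence $\|v\|_{H^1}\le C\ell$, and \eqref{eq:taylor} gives $\int\wh hv\le C\ell^2$. Every weak limit of $v/\ell$ is nonnegative, and therefore lies in $\cZ$. The last claim follows, because $\cN$ is $\cB$-orthogonal to $\cZ$.
\end{proof}

Let $h_F$ and $\cB_F$ be the first and second variations \eqref{eq:first} and \eqref{eq:second} of $\del F$ in the metric $g_{f'}$.

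\begin{lemma}\label{lem:expansion}
For all $\zeta\in H^1(\Sigma)$, with $\rho$ evaluated on $\del F$,
\begin{align}
\int h_F\zeta&=\int\wh h\zeta+\cB(v,\zeta)+b\int\chi\wh\Phi\,\gamma'(\rho)\zeta+o(\ell)\|\zeta\|_{H^1},\label{eq:exp1}\\
\cB_F[\zeta]&=\cB[\zeta]+b\int\chi\wh\Phi\,\gamma''(\rho)\zeta^2+o(1)\|\zeta\|_{H^1}^2.\label{eq:exp2}
\end{align}
\end{lemma}

\begin{proof}
Outside $F_k$ the area integrand of $g_{f'}$ is $e^W\Phi$, where $W=q+w_k-\wh w$. On $\del F$ we have $\rho=o(1)$. We also have $|\omega_\ell|+|D\omega_\ell|=o(1)$ there, since $\omega$ vanishes on $\wh E$. By \eqref{eq:rho} and \eqref{eq:q} it follows that on $\del F$,
\[
W=o(\ell),\qquad W_z=b\chi\gamma'(\rho)+o(\ell),\qquad W_{zz}=b\chi\gamma''(\rho)+o(1).
\]
We insert this into \eqref{eq:first} and \eqref{eq:second}. By Lemma~\ref{lem:height},
\[
\cA'(\wh y+v)[\zeta]=\int\wh h\zeta+\cB(v,\zeta)+o(\ell)\|\zeta\|_{H^1}
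\]
and $\cA''(\wh y+v)\to\cB$, which gives both formulae.
\end{proof}

\begin{prop}[Preservation of nondegeneracy]\label{prop:nondeg}
For small $\ell$, all leaves at times up to $t_k+L\ell^2$ are nondegenerate.
\end{prop}

\begin{proof}
Otherwise there are a sequence $\ell\to0$, degenerate leaves $F\supset F_k$, and functions $\psi_\ell\ge0$ with
\[
\|\psi_\ell\|_{L^2}=1,\qquad h_F\psi_\ell=0,\qquad\cB_F[\psi_\ell]=0.
\]
By \eqref{eq:exp2} and \eqref{eq:garding} we may assume that $\psi_\ell\rightharpoonup\psi\ne0$ in $H^1$. Equation \eqref{eq:exp1} gives $\int\wh h\psi=0$, so $\psi\in\cZ$ and $\cB[\psi]\ge0$. Now \eqref{eq:exp2} and lower semicontinuity show that $\psi\in\cN$, that $\cB[\psi_\ell]\to0$, and that
\[
\int\chi\gamma''(\rho)\psi_\ell^2\to0.
\]
In particular $\cB[\psi_\ell-\psi]\to0$, so $\psi_\ell\to\psi$ strongly in $H^1$. Lemma~\ref{lem:height} then yields $\cB(v,\psi_\ell)=o(\ell)$. Taking $\zeta=\psi_\ell$ in \eqref{eq:exp1} and using $\int\wh h\psi_\ell\ge0$, we obtain
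\[
\int\chi\,\ell^{-1}\gamma'(\rho)\psi_\ell\to0.
\]
By Lemma~\ref{lem:sigma} we have $\rho\ge\sigma$ on $\del F$. The two limits and \eqref{eq:gamma} imply $\int\chi\min(\psi,\psi^2)=0$, which contradicts \eqref{eq:chi}.
\end{proof}

\begin{prop}[Crossing the layer]\label{prop:exit}
There are $c_2,C_2>0$, independent of $L$, such that for small $\ell$ every leaf $F$ with $L\ell^2/2\le t\le L\ell^2$ satisfies
\[
v\ge(c_2L-C_2)\ell\quad\text{on }\supp\chi,\qquad|F|-|F_k|\ge c_2L\ell.
\]
\end{prop}

\begin{proof}
The constants in this proof do not depend on $L$, although the required smallness of $\ell$ does. Cover $\supp\chi$ by finitely many coordinate balls $U$ with $4U\Subset\Omega$. Take $\zeta=\psi_0$ in \eqref{eq:exp1}. Since $\wh h\psi_0=0$, $\cB(v,\psi_0)=o(\ell)$ and $\gamma'\le2\ell$, we obtain $\int h_F\psi_0\le C\ell$. So for every leaf with $0\le t\le L\ell^2$, the integral of $H$ over the part above $U$ is at most $C\ell$. By the Cauchy--Schwarz inequality, the integral of $H^{-1}$ over this part is at least $c/\ell$. The coarea formula and (W4) now show that the part of $F\setminus F_k$ above $U$ has volume at least $ct/\ell$. For $t\ge L\ell^2/2$ this proves the volume estimate, and it gives
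\[
\int_U(v+\ell^3)\ge cL\ell.
\]

We have $h_F\ge0$, and $|DW|\le C\ell$ by \eqref{eq:q}. Hence the first variation of $\wh y+v$ in the metric $\wh g$ is at least $-C\ell$, while that of $\wh y$ vanishes on $\Omega$. Subtracting, we see that $v+\ell^3\ge0$ is a weak supersolution on $\Omega$ of a uniformly elliptic equation in divergence form, with bounded coefficients and right hand side $-C\ell$. The weak Harnack inequality \cite[Theorem~8.18]{GT} gives $\int_U(v+\ell^3)\le C(\inf_Uv+\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
By Lemma~\ref{lem:limitdeg} the constructions of this section apply. Fix $L$ with $c_2L-C_2\ge3$ and $\beta c_2L\ge C_1$, and then take $\ell$ small. By Proposition~\ref{prop:nondeg} and Corollary~\ref{cor:criterion}, there is a good leaf $F$ at a time between $t_k+L\ell^2/2$ and $t_k+L\ell^2$. Proposition~\ref{prop:exit} and \eqref{eq:tail} show that $f'=w'$ outside $F$, and that
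\[
\|w'\|_{C^4}\le\beta|F_k|+C_1\ell\le\beta|F|.
\]
So $(f',w',F)$ is admissible. But $|F|\ge V-\ell^3+c_2L\ell>V$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first prove a more precise version of part (1).

\begin{thm}\label{thm:precise}
Under the assumptions of Theorem~\ref{thm:main} there is a smooth $f\ge0$ with $|f|+|\n f|+|\n^2f|<\ep$ such that the weak flow of $g_f$ exists and all its leaves are nondegenerate.
\end{thm}

\begin{proof}
We may assume $\ep\le1$. By Lemma~\ref{lem:landing} with $t=0$ and Corollary~\ref{cor:criterion}, there is an arbitrarily small $f^0\ge0$ with compact support such that $g_{f^0}$ has a good leaf $E^0$. Applying Proposition~\ref{prop:finite} repeatedly, we obtain compactly supported functions $f^j\ge0$ and good leaves $E^j\supset E^{j-1}$ of $g_{f^0+\dots+f^j}$ at times greater than $j$, such that $f^j=0$ on $E^{j-1}$. At each step the compact set is fixed before the size of the perturbation is chosen. We can therefore arrange that
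\[
|f^j|+|\n f^j|+|\n^2f^j|\le2^{-j-2}\ep\qquad\text{on }M.
\]

Let $u^j$ be the corresponding weak flows. By Lemma~\ref{lem:past}, $u^j=u^{j-1}$ on $E^{j-1}$. By (W2) the $u^j$ are uniformly bounded on each compact set, so the sets $E^j$ exhaust $M$. Hence $f=\sum f^j$ is a locally finite sum, and $\lim u^j$ is a proper, locally Lipschitz function. Every precompact competitor lies in some $E^j$. So this limit is the weak flow of $g_f$, and its leaves up to time $j$ are those of $u^j$. They are nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be as in Theorem~\ref{thm:precise}, and let $u$ now denote the weak flow of $g_f$. Part (1) follows from Corollary~\ref{cor:criterion}.

If (2) failed, there would be metrics $g_j\to g_f$ in $C^2$, equal to $g_f$ outside $K$, with degenerate leaves at times in $[0,T]$. By Lemma~\ref{lem:dependence} these leaves subconverge in $C^1$ to a leaf of $g_f$. This contradicts Lemma~\ref{lem:coercive}.

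For (3) we blow down, as in \cite{HI08}. For large $t$ choose $x_t\in\del E_t$, and rescale by $|x_t|^{-1}$, which does not change the time variable. Away from the origin the rescaled metrics converge to the Euclidean metric in $C^2_{\mathrm{loc}}$. By \cite[Lemma~7.1]{HI01}, $u(|x_t|\,x)-t\to n\log|x|$ locally uniformly. The gradient and regularity estimates used in Lemma~\ref{lem:compact} are local. They show that the rescaled hypersurfaces $\del E_t^+$ have uniformly bounded mean curvature and converge in $C^1$ to the unit sphere, which is nondegenerate.

Let $\tau$ and $c$ be given by Proposition~\ref{prop:start} for the radial collar of the sphere, and fix $0<s<\tau$ with $e^{s/n}<1+c\tau$. For all large $t$ the classical flow from $\del E_t^+$ satisfies $\ov E_{t+s}\subset G_\tau$. By Lemma~\ref{lem:identify}, the weak flow is classical on $(t,t+s]$. So the jump times are bounded, and by (1) there are finitely many.
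\end{proof}

\end{document}
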